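\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\A{\mathcal A}
\def\F{\mathfrak F}
\def\En{\mathfrak R}
\def\m{\mathfrak m}
\def\av#1{\langle #1\rangle}
\def\step#1#2{\par\medskip\noindent\underline{\it Step~#1.}\emph{ #2}\par\noindent}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}

\begin{document}

\title{Minimisers of the planar Riesz problem are discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We minimise, among planar sets of given area, the perimeter plus $\eps$ times the Riesz energy with kernel $|x|^{-\alpha}$. For every $\alpha\in(0,2)$ we prove that discs are the only minimisers up to the value of $\eps$ at which one disc and two distant equal discs have the same energy, and that no minimiser exists beyond it. For every $\eps$, generalised minimisers consist of equal discs.
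\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In Gamow's liquid drop model, surface tension holds a nucleus together while electrostatic repulsion tends to break it. We study the planar version of this competition, that is, the energy
\[
\F_\eps(E):=P(E)+\eps\,\En(E),\qquad \En(E):=\iint_{E\times E}g(y-x)\,dy\,dx,
\]
on the class $\A$ of measurable sets $E\subseteq\R^2$ of area $\pi$. The main example is the Riesz kernel $g(x)=|x|^{-\alpha}$, which is locally integrable for $0<\alpha<2$. For this kernel, changing $\eps$ is the same as changing the area.

The unit disc $B$ is the only minimiser when $\eps$ is small. For Riesz kernels this is due to Kn\"upfer and Muratov \cite{KM}, see also \cite{FFMMM}. Novaga and Pratelli \cite[Theorem~1.1]{NP} proved it for radial, decreasing, positive definite kernels with $\int_0^1g(t)\,dt<\infty$. Carazzato, Fusco and Pratelli \cite{CFP} then treated all radial, decreasing, locally integrable kernels, in any dimension. These results do not say where the minimality of the disc ends, or what happens afterwards.

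For Riesz kernels, the expected answer is that balls are minimal until it becomes convenient to split into two equal balls, and that existence fails from then on (see \cite{CP,FN}). In the plane this was proved for small $\alpha$ in \cite{KM}, with an explicit range in \cite{MZ}; small exponents in higher dimension are treated in \cite{BC}. Frank and Nam \cite{FN} obtained existence up to the expected threshold. Recently, Chodosh and Gianocca \cite{CG} settled the Coulomb case in $\R^3$, Gao and Zhang \cite{GZ} extended their result to nearby exponents, and the planar case $\alpha=1$ was solved in \cite{Pl}. Here we prove the planar conjecture for all exponents.

\begin{theorem}\label{main}
Let $0<\alpha<2$ and $g(x)=|x|^{-\alpha}$, and set
\[
\bar\eps:=\frac{\sqrt2-1}{1-2^{\alpha/2-1}}\,\frac{2\pi}{\En(B)},\qquad\text{where}\qquad
\En(B)=\frac{2^{3-\alpha}\pi^{3/2}\,\Gamma(\frac{3-\alpha}2)}{(2-\alpha)\,\Gamma(3-\frac\alpha2)}.
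\]
If $0<\eps\le\bar\eps$, the minimisers of $\F_\eps$ in $\A$ are exactly the unit discs. If $\eps>\bar\eps$, there is no minimiser. For every $\eps>0$,
\begin{equation}\label{inf}
\inf_{\A}\F_\eps=\min_{H\in\{1,2,\dots\}}\Big(2\pi\sqrt H+\eps\,\En(B)\,H^{\alpha/2-1}\Big),
\end{equation}
and the generalised minimisers are exactly the families of $H$ equal discs, with $H$ optimal in \eqref{inf}.
\end{theorem}

\noindent As in \cite{NP}, a \emph{generalised minimiser} is a finite family of sets $E^i$, of positive areas adding up to $\pi$, which minimises $\sum_i\F_\eps(E^i)$.

The theorem follows from an inequality which does not involve $\eps$. Put $q:=2-\alpha$. A family of $H$ equal discs of total area $\pi$, at infinite mutual distance, has perimeter $2\pi\sqrt H$ and Riesz energy $H^{-q/2}\En(B)$. Let $\varphi:[1,\infty)\to\R$ be the piecewise affine function which agrees with $R^{-q}$ at the points $R=\sqrt H$.

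\begin{theorem}\label{ineq}
Let $0<\alpha<2$ and $g(x)=|x|^{-\alpha}$. If $E\in\A$ is indecomposable and is not a disc, then
\[
\frac{\En(E)}{\En(B)}>\varphi\Big(\frac{P(E)}{2\pi}\Big).
\]
\end{theorem}

For general kernels one cannot expect all minimisers to be balls, see \cite{BMP}. Our method still gives an explicit value, which we do not claim to be optimal, for the constant in \cite[Theorem~1.1]{NP}, for all superpositions of Yukawa kernels. We write $I_j,K_j$ for the modified Bessel functions.

\begin{prop}\label{general}
Let $g(x)=\int_0^\infty K_0(k|x|)\,d\m(k)$, where $\m\neq0$ is a positive measure on $(0,\infty)$, and assume $\En(B)<\infty$. Set $p=I_1K_1$, $\ell=1-2kI_1K_0-k^2K_1^2$ and $M(k)=\sup_{0<z\le k}\max\{z\ell(z),z^2|p'(z)|\}$. Then $C_g:=2\pi\int M(k)k^{-3}\,d\m(k)$ is finite, and unit discs are the only minimisers of $\F_\eps$ in $\A$ for $0<\eps<1/C_g$.
\end{prop}

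A lower bound for the Riesz energy in terms of the perimeter is also the key step in \cite{Pl}. To obtain ours, we write the Riesz kernel as a superposition of Yukawa kernels, whose energies have a local variational characterisation. We test it with functions of the distance from the boundary. This is the method of parallel curves of Makai \cite{Mak} and Payne and Weinberger \cite{PW}; parallel bodies have also been used for the planar fractional perimeter, see the account in \cite{FLZ}. For sets of small perimeter this test function is not good enough for all $\alpha$. We then measure the distance from a rounder curve, which we control through the Fourier series of Hurwitz \cite{Hur}. The only numerical input is the value of $I_0,I_1,K_0,K_1$ at $1,2,3$. The argument is specific to the plane.

The paper is organised as follows. Section~\ref{secnot} collects the notation and the computations for the disc. Section~\ref{secconn} contains the basic estimate for indecomposable sets and the proof of Proposition~\ref{general}. In Section~\ref{secround} we improve this estimate by rounding the boundary, and in Section~\ref{secmain} we prove Theorems~\ref{ineq} and~\ref{main}.

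\section{Notation and preliminary results}\label{secnot}

Sets are identified up to null sets. A set of finite perimeter is \emph{indecomposable} if it cannot be split into two parts of positive area whose perimeters add up to its own. We use two facts from \cite{ACMM}. First, a set of finite area and perimeter is the disjoint union of countably many indecomposable components, whose perimeters add up. Second, an indecomposable planar set of finite area has the form
\begin{equation}\label{structure}
E=\widetilde E\setminus\bigcup\nolimits_{i\ge1}H_i,\qquad P(E)=P(\widetilde E)+\sum\nolimits_{i\ge1}P(H_i).
\end{equation}
Here $\widetilde E$ and the pairwise disjoint holes $H_i\subseteq\widetilde E$ are interiors of rectifiable Jordan curves, and their perimeters are the lengths of these curves.

\begin{lemma}[Sz.-Nagy \cite{SzN}]\label{nagy}
Let $\Omega$ be a component of the complement of a rectifiable Jordan curve, or of a closed polygonal curve in general position, and let $L$ be the length of $\partial\Omega$. For every Borel function $\phi\ge0$,
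\[
\int_\Omega\phi(\dist(x,\partial\Omega))\,dx\le\int_0^\infty\phi(r)\,(L\mp2\pi r)_+\,dr,
\]
with the sign $-$ if $\Omega$ is bounded and $+$ otherwise.
\end{lemma}

\noindent For polygons this is the classical bound on the length of parallel curves, combined with the coarea formula. Jordan curves are reached through inscribed simple polygons and Fatou's lemma.

For $k>0$ we define
\[
J_k(u,E):=\int_{\R^2}k^{-2}|\nabla u|^2+(u-\chi_E)^2,\qquad N_k(E):=\min_{u\in H^1(\R^2)}J_k(u,E).
\]
The optimal $u$ solves $-\Delta u+k^2u=k^2\chi_E$, so that
\begin{equation}\label{Nk}
N_k(E)=|E|-\frac{k^2}{2\pi}\iint_{E\times E}K_0(k|y-x|)\,dy\,dx.
\end{equation}
Since $\int_0^\infty K_0(kr)k^{\alpha-1}dk=2^{\alpha-2}\Gamma(\alpha/2)^2r^{-\alpha}$, for the Riesz kernel we get
\begin{equation}\label{mix}
\En(E)=\frac{2^{3-\alpha}\pi}{\Gamma(\alpha/2)^2}\,\big\langle|E|-N_k(E)\big\rangle,\qquad\text{where}\quad\av h:=\int_0^\infty h(k)\,k^{-1-q}\,dk.
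\end{equation}

Bessel functions without argument are evaluated at $k$. For $E=B$ the optimal function is $f(|x|)$, where
\[
f(s)=1-kK_1I_0(ks)\quad(0\le s\le1),\qquad f(s)=kI_1K_0(ks)\quad(s\ge1).
\]
We set
\[
y=kK_1,\qquad U=f(0)=1-y,\qquad v=f(1)=kI_1K_0,\qquad p=I_1K_1,\qquad b=k^2p.
\]
The function $f$ is decreasing, $|f'|\le b$, and $N_k(B)=2\pi p$. We also set
\[
e(s)=k^{-2}f'(s)^2+\big(f(s)-\chi_{(0,1)}(s)\big)^2-y^2\chi_{(0,1)}(s)\ge0,
\]
and $\ell^-=\int_0^1e$, $\ell^+=\int_1^\infty e$, $\ell=\ell^-+\ell^+$, $\tau=\ell/b$. Both $h=1-f$ on $(0,1)$ and $h=f$ on $(1,\infty)$ satisfy $\big(s(h'^2-k^2h^2)\big)'=-(h'^2+k^2h^2)$. Therefore
\begin{equation}\label{ell}
\ell^-=y^2(I_0^2-I_1^2-1),\qquad\ell^+=k^2p^2-v^2,\qquad\ell=1-2v-y^2=2p+kp'-y^2.
\end{equation}
Moreover, $N_k(B)=\pi y^2+2\pi\int_0^\infty s\,e(s)\,ds$ gives
\begin{equation}\label{c0}
c_0:=2\int_0^\infty(s-1)e(s)\,ds=2p-y^2-2\ell.
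\end{equation}
We need the following values, rounded to six decimals (see \cite[Chapter~9]{AS}).
\[
\begin{array}{c|cccc}
k&I_0&I_1&K_0&K_1\\\hline
1&1.266066&0.565159&0.421024&0.601907\\
2&2.279585&1.590637&0.113894&0.139866\\
3&4.880793&3.953370&0.034740&0.040156
\end{array}
\]

\begin{lemma}\label{bessel}
\begin{enumerate}
\item[(i)] The function $\tau$ is decreasing and $0<\tau\le1$.
\item[(ii)] We have $v^2\le k\ell^+$. For $k\le3$ we have $\ell\le r(k)\ell^+$, where $r(k):=3$ on $(0,1]$ and $r(k):=3.67$ on $(1,3]$.
\item[(iii)] We have $\int_0^\infty\ell\,dk/k=1/2$. The numbers $X_j=\int_{j-1}^j\ell\,dk/k$ and $Y_j=\int_{j-1}^jb\,dk/k$ satisfy
\[
X_1>0.1278,\quad X_2>0.1311,\quad X_3>0.0737,\qquad Y_1<0.1987,\quad Y_2<0.4033,\quad Y_3<0.4636.
\]
In particular, $\int_0^\infty\tau\ell\,dk/k>0.1365$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{ell} we have $\ell^\pm=2k^2p^2m^\pm$, hence $\tau=2p(m^-+m^+)$, with
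\[
m^-=\frac{I_0^2-I_1^2-1}{2I_1^2}=\frac1{I_1^2}\int_0^kI_1(z)^2\,\frac{dz}z,\qquad m^+=\frac12\Big(1-\frac{K_0^2}{K_1^2}\Big).
\]
Writing $I_1^2=\sum_{j\ge1}a_jk^{2j}$ with $a_j>0$, we see that $m^-$ is the mean of $1/(2j)$ with weights $a_jk^{2j}$, so it decreases. It is classical that $p$ decreases and $K_0/K_1$ increases. As $p$ and $m^\pm$ tend to $1/2$ for $k\to0$, (i) follows.

Next, $\ell^+\ge-\frac2k\int_1^\infty ff'=v^2/k$. Thus $k^2p^2\le(1+k)\ell^+$ and $\ell/\ell^+\le1+2(1+k)m^-$. The table gives $m^-(1)<0.444$ and $m^-(2)<0.33$, which proves (ii).

For (iii), one checks by differentiation, and by letting $k\to0$, that
\[
\int_0^k\ell\,\frac{dz}z=\frac12-I_0K_0+kK_0K_1-\frac{k^2}2(K_1^2-K_0^2),\qquad
\int_0^kb\,\frac{dz}z=\frac{k^2}2(I_0K_0+I_1K_1)-kI_1K_0.
\]
The bounds follow from the table. Finally, $\int\tau\ell\,dk/k\ge\sum_jX_j^2/Y_j$ by Cauchy--Schwarz.
\end{proof}

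\begin{lemma}\label{mellin}
For $0<q<2$, the number $\kappa:=2\av\ell/\av{1-2p}>0$ satisfies
\[
2\av{1-y^2}=(2+q+\kappa)\av{1-2p},\qquad q-\kappa\ge\frac{q^2(1+q)}8.
\]
\end{lemma}

\begin{proof}
By \eqref{ell}, $1-y^2=\ell+(1-2p)+\frac k2(1-2p)'$, and an integration by parts gives the identity. The Mellin transforms of $K_1^2$ and $I_1K_1$ \cite[6.576]{GR}, continued past their pole at $q=0$, are
\[
\av{1-y^2}=-\frac{\Gamma(2-\frac q2)\Gamma(1-\frac q2)^2\Gamma(-\frac q2)}{2^{1+q}\,\Gamma(2-q)},\qquad
\av{1-2p}=-\frac{\Gamma(1-\frac q2)\Gamma(-\frac q2)\Gamma(\frac{1+q}2)}{2\sqrt\pi\,\Gamma(2+\frac q2)}.
\]
The second one and \eqref{mix} give the value of $\En(B)$ in Theorem~\ref{main}. By the duplication and reflection formulas, and the products for sine and cosine,
\[
2+q+\kappa=\frac{\pi q(4-q^2)\cot(\pi q/2)}{4(1-q)}=2(1+q)\,\Pi,\qquad\Pi:=\prod_{j\ge3}\Big(1-\frac{q^2}{j^2}\Big)^{(-1)^{j+1}}.
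\]
All coefficients of $-\log\Pi$, as a power series in $q^2$, are positive, and the first is $\pi^2/12-3/4>0.0724$. Hence $q-\kappa=2(1+q)(1-\Pi)\ge2(1+q)(1-e^{-0.0724q^2})$. We conclude since $1-e^{-x}\ge0.868\,x$ for $0\le x\le0.2896$.
\end{proof}

\section{The basic estimate for indecomposable sets}\label{secconn}

In this section $k>0$ is fixed. For $0\le t<1$ we use the profile $f$ translated by $t$, so that the boundary corresponds to $s=1-t$. We define
\[
\tilde e(s):=e(s)-\big(\ell-2b(1-s)\big)\chi_{(1-t,1)}(s)\quad(s>0),\qquad\tilde e(s):=0\quad(s\le0).
\]
On $(1-t,1)$ we have $k^{-2}f'^2+f^2=e-\ell+2(f-v)$ by \eqref{ell}, and $f-v\le b(1-s)$. Therefore
\begin{equation}\label{etilde}
\tilde e\ge k^{-2}f'^2+f^2\quad\text{on }(1-t,\infty),\qquad\tilde e=k^{-2}f'^2+(1-f)^2-y^2\quad\text{on }(0,1-t).
\end{equation}
A direct integration gives
\begin{equation}\label{muc}
\mu:=\int\tilde e=\ell(1-t)+bt^2,\qquad c:=2\int(s-1+t)\,\tilde e(s)\,ds=c_0+2\ell t-\ell t^2+\tfrac23bt^3.
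\end{equation}

We first show that a hole costs no more, per unit length, than the best one-dimensional transition between $0$ and $U$. Let $W(z)=\min\{z^2,(1-z)^2-y^2\}$ for $0\le z\le U$, and
\[
\mu_*:=\frac2k\int_0^U\sqrt{W(z)}\,dz=\frac1k\Big(\frac{1-y^2}2+y^2\log y\Big).
\]
By \eqref{etilde}, $\tilde e\ge\frac2k|f'|\sqrt{W(f)}$. Also, $2k\mu_*-U^2=2y(1-y+y\log y)\ge0$. Hence
\begin{equation}\label{mustar}
\mu_*\le\mu,\qquad U^2\le2k\mu_*\le2k\ell,
\end{equation}
the last inequality being the first one for $t=0$.

\begin{lemma}\label{hole}
Let $H$ be the interior of a rectifiable Jordan curve. There is a Lipschitz function $u:\R^2\to[0,U]$, equal to $U$ outside a bounded set, such that
\[
\int_{\R^2}k^{-2}|\nabla u|^2+\int_Hu^2+\int_{\R^2\setminus H}\big((1-u)^2-y^2\big)\le\mu_*P(H).
\]
\end{lemma}

\begin{proof}
Write $P(H)=2\pi\rho$. If $k\rho<1$ we take $u\equiv U$; the left-hand side is at most $\pi\rho^2U^2\le2\pi\rho\mu_*$ by \eqref{mustar}.

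Let then $k\rho\ge1$. With $F_0=(1-y^2)/2$ and $z_0=-k^{-1}\log y$, define
\[
F(z)=F_0e^{kz}\ \ (z\le0),\qquad F(z)=1-y\cosh\big(k(z_0-z)\big)\ \ (0\le z\le z_0),\qquad F(z)=U\ \ (z\ge z_0).
\]
Then $k^{-2}F'^2=W(F)$, so $2k^{-2}\int F'^2=\mu_*$. Moreover, $0\le F'(z)\le F'(-z)$ for $z>0$. Let $d\ge-\rho$ be the signed distance from $\partial H$, negative in $H$, and take $u=F(d+d^2/(2\rho))$. We apply Lemma~\ref{nagy} on both sides of $\partial H$ and change variable to $z=d+d^2/(2\rho)$. The left-hand side is then at most
\[
\frac{2\pi\rho}{k^2}\int_{-\rho/2}^\infty\Big(2+\frac{2z}\rho\Big)F'^2\,dz
=2\pi\rho\mu_*+\frac{4\pi}{k^2}\bigg(\int_{-\rho/2}^\infty zF'^2\,dz-\rho\int_{-\infty}^{-\rho/2}F'^2\,dz\bigg).
\]
The last bracket is at most $\int_{\rho/2}^\infty(z-\rho)F'(-z)^2dz=F_0^2e^{-k\rho}(1-k\rho)/4\le0$.
\end{proof}

\begin{prop}\label{basic}
If $E$ is indecomposable and $\pi\le|E|<\infty$, then for every $0\le t<1$
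\[
N_k(E)\le y^2|E|+\mu P(E)+\pi c.
\]
\end{prop}

\begin{proof}
We use \eqref{structure}. By the $L^1$ continuity of $N_k$ we may assume that there are finitely many holes. Let $d$ be the signed distance from $\partial\widetilde E$, and set $u_0=f((1-t+d)_+)$ and $H_0=\R^2\setminus\widetilde E$. For $i\ge1$, let $u_i$ be given by Lemma~\ref{hole} for $H_i$. Consider, for $i\ge0$, the densities
\[
e_i=k^{-2}|\nabla u_i|^2+u_i^2\chi_{H_i}+\big((1-u_i)^2-y^2\big)\chi_{\R^2\setminus H_i},
\]
all of whose terms are nonnegative. We have $e_0\le\tilde e(1-t+d)$ by \eqref{etilde}, and $P(\widetilde E)\ge2\pi$. So Lemma~\ref{nagy} gives $\int e_0\le\mu P(\widetilde E)+\pi c$. For $i\ge1$ we have $\int e_i\le\mu P(H_i)$ by \eqref{mustar}.

Now let $u=\min_iu_i$. Almost everywhere there is $j$ with $u=u_j$ and $\nabla u=\nabla u_j$. At a point of $E$, the number $(1-u)^2-y^2$ is a term of $e_j$. At a point of $H_i$, we have $u^2\le u_i^2$, which is a term of $e_i$. Hence $J_k(u,E)\le y^2|E|+\sum_i\int e_i$.
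\end{proof}

\begin{proof}[Proof of Proposition~\ref{general}]
The function $M$ is bounded, and $M(k)=O(k^3|\log k|)$ as $k\to0$. So $M(k)\le Ck(1-2p(k))$, and $C_g$ is finite because $\En(B)=2\pi^2\int k^{-2}(1-2p)\,d\m$.

Let $E\in\A$ have finite perimeter and components $E_i$ of area $\pi r_i^2$. Note that $N_k(rE)=r^2N_{kr}(E)$. Thus Proposition~\ref{basic} with $t=0$, applied to $E_i/r_i$, gives
\[
N_k(E_i)\le2\pi r_i^2p(kr_i)+r_i\ell(kr_i)\big(P(E_i)-2\pi r_i\big)\le2\pi r_i^2p(k)+\frac{M(k)}k\big(P(E_i)-2\pi r_i^2\big),
\]
where we used $p(kr)-p(k)\le M(k)(1-r)/(kr)$. By \eqref{Nk}, $N_k(E)\le\sum_iN_k(E_i)$. Summing over $i$ and integrating against $2\pi k^{-2}d\m$, we find $\En(B)-\En(E)\le C_g(P(E)-2\pi)$. The isoperimetric inequality concludes the proof.
\end{proof}

For the Riesz kernel we are free to rescale. If $E\in\A$ has perimeter $2\pi R>2\pi$, then $RE$ satisfies, with $n=R^2>1$,
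\begin{equation}\label{norm}
|E|=\pi n,\qquad P(E)=2\pi n.
\end{equation}
From now on we fix
\[
\xi:=1-\frac1n,\qquad t:=\frac{\tau\xi}2\le\frac\xi2,\qquad\Phi:=2p+(y^2+2\ell)(n-1).
\]
Since $2bt=\ell\xi$, formulas \eqref{c0} and \eqref{muc} give
\begin{equation}\label{alg}
y^2n+2\mu n+c=\Phi-\ell\Big((n-1)t+t^2\big(1-\tfrac\xi3\big)\Big).
\end{equation}
By Proposition~\ref{basic}, every indecomposable set satisfying \eqref{norm} then obeys
\begin{equation}\label{first}
N_k(E)\le\pi\big(\Phi-(n-1)\,\ell\,t\big).
\end{equation}

\section{Rounding the boundary}\label{secround}

To improve \eqref{first} for $n$ close to $1$, we move the outer boundary of $E$ a fraction $\theta$ of the way towards a circle. The new curve may cross itself, and the following conditions serve to control the resulting loops.

\begin{defin}\label{adm}
Let $1<n<2$, $0<k\le3$ and $0<\theta<1$. Set $\sigma=1-\theta$ and $\nu=\sqrt{n(2-n)}$, and let $\zeta>0$ solve $2\zeta(\zeta+\nu)=\sigma^2n(n-1)$. We call $\theta$ \emph{admissible} for $(n,k)$ if
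\begin{align*}
&\text{\rm(a)}\ \ \zeta\big((1+\tfrac1n)\,r(k)+k\big)<2,&&\text{\rm(b)}\ \ 2\zeta\,I_1^2/k^2<(1-\xi/2)^3,\\
&\text{\rm(c)}\ \ (n-1)(\tfrac1n+2k)<4\sigma^2,&&\text{\rm(d)}\ \ 2\xi<\sigma^2(1+\nu).
\end{align*}
\end{defin}

\noindent Since $\zeta/n$ solves $2z(z+\sqrt{2/n-1})=\sigma^2\xi$, it increases with $n$. It follows that an admissible $\theta$ remains admissible when $n$ or $k$ decreases. Condition (d) is equivalent to $\nu+\zeta>1$.

\begin{prop}\label{round}
Let $E$ be indecomposable and satisfy \eqref{norm}. If $\theta$ is admissible for $(n,k)$, then
\[
N_k(E)\le\pi\bigg(\Phi-(n-1)\,\ell\,\Big[2\theta-\theta^2\Big(1+\frac{n^2}\tau\Big)+t-\frac{t^2}3\Big]\bigg).
\]
\end{prop}

\begin{proof}
We set $\omega:=\ell-2bt=\ell/n$ and divide the proof into five steps.

\step{I}{The rounded curve.}
With the notation \eqref{structure}, let the holes have total area $\pi h$ and total perimeter $2\pi\rho$, so that $\sqrt h\le\rho$. Parametrise $\partial\widetilde E$ counterclockwise, with constant speed $n-\rho$, as $\gamma(s)=\sum_{j\in\mathbb Z}\gamma_je^{ijs}$. Then $\sum j^2|\gamma_j|^2=(n-\rho)^2$ and $\sum j|\gamma_j|^2=n+h$, so
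\begin{equation}\label{D}
0\le D:=\sum j(j-1)|\gamma_j|^2=(n-\rho)^2-n-h\le n(n-1)-2n\sqrt h.
\end{equation}
Let $\eta=\gamma-\gamma_0-\gamma_1e^{is}$ and $\Gamma=\gamma-\theta\eta$. We call $2\pi\Lambda$ the length of $\Gamma$ and $w$ its winding number, and we set $A=\frac1\pi\int w$. The Fourier coefficients of $\Gamma$ are $\Gamma_j=\gamma_j$ for $j=0,1$, and $\Gamma_j=\sigma\gamma_j$ otherwise. We have $\Lambda^2\le\sum j^2|\Gamma_j|^2$ and $A=\sum j|\Gamma_j|^2$, and also $\sum_{j\ne1}j|\gamma_j|^2\le D$. Therefore
\begin{equation}\label{hur}
\Lambda^2-A\le\sigma^2D\le2\zeta(\zeta+\nu),\qquad A\ge n-(1-\sigma^2)n(n-1)=\nu^2+2\zeta(\zeta+\nu).
\end{equation}

Consider the homotopy $(s,\lambda)\mapsto\gamma(s)-\lambda\eta(s)$, with $0\le\lambda\le\theta$. It covers almost every point at least $|\chi_{\widetilde E}-w|$ times. Its Jacobian is at most $n|\eta(s)|$, because $|\gamma'-\lambda\eta'|\le(1-\lambda)|\gamma'|+\lambda|\gamma_1|\le n$. The image of $(s,\lambda)$ lies within $(\theta-\lambda)|\eta(s)|$ of $\Gamma$. Since $\int|\eta|^2\le\pi D$, the area formula yields
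\begin{equation}\label{sweep}
\int|\chi_{\widetilde E}-w|\,\dist(x,\Gamma)\,dx\le\frac\pi2\,n\theta^2D.
\end{equation}

Replacing $\Gamma$ by a $W^{1,2}$-close curve changes \eqref{hur}, and the above proof of \eqref{sweep}, by arbitrarily small errors. The conditions (a)--(d) are strict. So we may assume that $\Gamma$ is polygonal and in general position, and we omit these errors.

\step{II}{The loops are small.}
Let $\Omega_j=\{w\ge j\}$ for $j\ge1$ and $\Omega_j=\{w<j\}$ for $j\le0$. Write $|\Omega_j|=\pi a_j^2$ and $L_j=P(\Omega_j)\ge2\pi a_j$, so that $\sum L_j=2\pi\Lambda$. With $a=\sum_{j\ne1}a_j$ we have
\[
a_1+a\le\Lambda,\qquad A\le a_1^2+a^2,\qquad A\le a_1\Lambda.
\]
By \eqref{hur}, $\Lambda^2<2A$, hence $a_1>\Lambda/2>a$. Moreover, $2a_1a\le\Lambda^2-A\le2\zeta(\zeta+\nu)$, and then $(a_1-a)^2\ge A-2a_1a\ge\nu^2$. Thus $a_1\ge a+\nu$ and $a(a+\nu)\le\zeta(\zeta+\nu)$, that is, $a\le\zeta$. Finally, $a_1^2\ge A-\zeta^2\ge(\nu+\zeta)^2>1$ by (d). We have shown that
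\begin{equation}\label{loops}
L_1>2\pi,\qquad|\Omega_j|\le\frac\zeta2\,L_j\quad\text{for }j\ne1.
\end{equation}

\step{III}{The test function.}
Define $d=-\dist(\cdot,\Gamma)$ where $w=1$, $d=\dist(\cdot,\Gamma)$ where $w=0$, and $d=0$ elsewhere. This function is Lipschitz. Let $u=f((1-t+d)_+)$, and let $\chi$ be the characteristic function of $\{d<t\}$. We have
\[
(u-\chi_{\widetilde E})^2=(u-\chi)^2+(\chi_{\widetilde E}-\chi)(1-2u),\qquad1-2u=y^2+\ell+2(v-u).
\]
Both $\chi_{\widetilde E}-\chi$ and $v-u$ have the sign of $d-t$, and $|v-u|\le b|d-t|$. Hence
\[
(\chi_{\widetilde E}-\chi)(1-2u)\le(\chi_{\widetilde E}-\chi)(y^2+\omega+2bd).
\]
Splitting $\chi_{\widetilde E}-\chi=(\chi_{\widetilde E}-w)+(w-\chi)$ and using \eqref{sweep}, we obtain
\begin{equation}\label{J}
J_k(u,\widetilde E)\le\pi y^2(n+h)+\pi\omega(n+h-A)+\pi bn\theta^2D+\int\Theta,
\end{equation}
where
\[
\Theta:=k^{-2}|\nabla u|^2+(u-\chi)^2-y^2\chi+(w-\chi)(\omega+2bd).
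\]

\step{IV}{The bound $\int\Theta\le2\pi\mu\Lambda+\pi c$.}
Let $\mu^-=\int_0^{1-t}\tilde e$ and $\mu^+=\int_{1-t}^\infty\tilde e$, so that $\mu=\mu^-+\mu^+$. Where $w\in\{0,1\}$ we have $\Theta=\tilde e(1-t+d)$. We apply Lemma~\ref{nagy} to each component of $\R^2\setminus\Gamma$.

The components with $w=1$ have total perimeter $L_1+L_2>2\pi$. So their parallel curves at distance $r\le1$ have total length at most $L_1+L_2-2\pi r$. The components with $w=0$ have total perimeter $L_0+L_1$, and only one of them is unbounded. Therefore
\[
\int_{\{w\in\{0,1\}\}}\Theta\le\mu^-(L_1+L_2)+\mu^+(L_0+L_1)+\pi c.
\]

On the remaining components, $u=f(1-t)\ge v$ and $\chi=1$. So there
\[
\Theta\le(1-v)^2-y^2+(w-1)\omega=\ell+v^2+(w-1)\omega.
\]
By Lemma~\ref{bessel}(ii), \eqref{loops} and (a),
\[
\int_{\{w\ge2\}}\Theta\le(\ell+\omega+v^2)\sum_{j\ge2}|\Omega_j|\le\ell^+\sum_{j\ge2}L_j\le\mu^+\sum_{j\ge2}L_j.
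\]
Where $w\le-1$ we have $\Theta\le v^2\le y^2I_1^2$, since $2\omega\ge\ell$ and $K_0\le K_1$. On the other hand, $e(s)=y^2\big(I_0(ks)^2+I_1(ks)^2-1\big)\ge\frac34y^2k^2s^2$ for $s<1$. This gives $\mu^-\ge\frac14y^2k^2(1-\xi/2)^3$. By \eqref{loops} and (b), we get $\int_{\{w\le-1\}}\Theta\le\mu^-L_0$. Adding the three estimates proves the claim.

\step{V}{Conclusion.}
Since $u\le U$, we have $J_k(u,E)\le J_k(u,\widetilde E)+\pi(2U-1)h$, and we note that $y^2+2U-1=U^2$. By \eqref{hur},
\[
2\mu\Lambda-\omega A\le\frac{\mu^2}\omega+\omega(\Lambda^2-A)\le\frac{\mu^2}\omega+\omega\sigma^2D.
\]
So \eqref{J} and Step~IV give
\[
\frac{N_k(E)}\pi\le y^2n+c+\frac{\mu^2}\omega+\omega n+(\omega+U^2)h+(\omega\sigma^2+bn\theta^2)D.
\]
By \eqref{D}, $\sqrt h\le(n-1)/2$. Hence \eqref{mustar} and (c) imply $(\omega+U^2)h\le2n\sqrt h\,\omega\sigma^2$. Using \eqref{D} again, we may then replace $h$ by $0$ and $D$ by $n(n-1)$. Since $\omega n=\ell$, the result reads
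\[
\frac{N_k(E)}\pi\le y^2n+2\mu n+c+\frac{n(\ell-\mu)^2}\ell-(n-1)\ell\Big[2\theta-\theta^2\Big(1+\frac{n^2}\tau\Big)\Big].
\]
Here $\ell-\mu=\ell t(1-\xi/2)$, and
\[
n\Big(1-\frac\xi2\Big)^2-\Big(1-\frac\xi3\Big)=(n-1)\,\frac{3n+1}{12n}\le\frac{n-1}3.
\]
The statement now follows from \eqref{alg}.
\end{proof}

We now choose $\theta$. Recall that $n=R^2$, and set
\[
\delta:=R-1,\qquad\Psi(\delta):=0.17-0.255\,\delta-0.31\,\delta^2.
\]

\begin{lemma}\label{gain}
For every $n>1$ there is a bounded, nonincreasing function $\psi:(0,\infty)\to[0,\infty)$ such that every indecomposable set satisfying \eqref{norm} obeys
\begin{equation}\label{psi}
N_k(E)\le\pi\big(\Phi-(n-1)\,\ell\,\psi(k)\big)\qquad\text{for all }k>0.
\end{equation}
Its mean $\psi_0:=2\int_0^\infty\psi\ell\,dk/k$ satisfies $\psi_0\ge0.1365\,\xi$, and also $\psi_0\ge\Psi(\delta)$ if $n\le2$.
\end{lemma}

\begin{proof}
By \eqref{first} and Lemma~\ref{bessel}, the function $\psi=t=\tau\xi/2$ satisfies \eqref{psi}, is decreasing, and has mean at least $0.1365\,\xi$. For $R\ge1.32$ this is enough, because then $0.1365\,\xi>0.058>\Psi(0.32)\ge\Psi(\delta)$.

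For $1<R\le1.32$ we use the following values $\theta_j$, each for the range $k\le j$.
\[
\begin{array}{c|ccc|ccc}
\text{range of }R&\theta_1&\theta_2&\theta_3&\multicolumn{3}{c}{\text{upper bounds for }\zeta}\\\hline
(1,\,1.15]&0.34&0.20&0.10&0.090&0.128&0.157\\
(1.15,\,1.24]&0.25&0.20&-&0.219&0.244&-\\
(1.24,\,1.32]&0.27&-&-&0.342&-&-
\end{array}
\]
By monotonicity, it suffices to check that $\theta_j$ is admissible for $k=j$ and $R$ equal to the right endpoint. This is a substitution into Definition~\ref{adm}, using the listed bounds for $\zeta$. The closest cases are:
\begin{itemize}
\item in (a), $1.97<2$ for the second row with $j=2$, and $1.96<2$ for the third row;
\item in (b), $0.55<0.67$ for the first row with $j=3$;
\item in (c), $2.51<2.56$ for the second row with $j=2$;
\item in (d), $0.86<0.88$ for the third row.
\end{itemize}

Let $\psi(k)$ be the largest among $t$ and the numbers
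\[
2\theta_j-\theta_j^2\Big(1+\frac{n^2}\tau\Big)+\Big(1-\frac\xi6\Big)t,
\]
where $j\ge k$ runs over the indices present in the relevant row. This function is nonincreasing, because $\tau$ is. It satisfies \eqref{psi} by Proposition~\ref{round}, since $t\le\xi/2$. We bound $\psi$ from below using $\theta_j$ on $(j-1,j]$, and we note that $0.1365(1-\xi/6)\ge1/8$ here. We find
\[
\psi_0\ge2\sum_j\Big((2\theta_j-\theta_j^2)X_j-R^4\theta_j^2Y_j\Big)+\frac\xi8\ge S(R):=S_0-S_1R^4+\frac{1-R^{-2}}8.
\]
By Lemma~\ref{bessel}(iii) we can take the following constants.
\[
\begin{array}{c|cc|c|c}
\text{endpoints}&S_0&S_1&S\text{ there is at least}&\Psi\text{ there is at most}\\\hline
1,\ 1.15&0.266&0.088&0.178,\ 0.142&0.170,\ 0.125\\
1.15,\ 1.24&0.206&0.058&0.135,\ 0.112&0.125,\ 0.091\\
1.24,\ 1.32&0.119&0.029&0.094,\ 0.084&0.091,\ 0.057
\end{array}
\]
The second derivative of $S-\Psi$ is $0.62-12S_1R^2-\frac34R^{-4}$, which is negative on each interval. So $S>\Psi$ throughout.
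\end{proof}

\section{Minimisers for the Riesz kernel}\label{secmain}

In this section $g(x)=|x|^{-\alpha}$ and $q=2-\alpha\in(0,2)$.

\begin{proof}[Proof of Theorem~\ref{ineq}]
Let $P(E)=2\pi R$, so that $R>1$, and let $n=R^2$.

\step{I}{Integration in $k$.}
We apply Lemma~\ref{gain} to $RE$ and obtain
\[
|RE|-N_k(RE)\ge\pi\Big(1-2p+(n-1)\big(1-y^2-2\ell+\ell\psi\big)\Big).
\]
Both $\psi$ and $k^{-q}$ are nonincreasing, and $2\ell\,dk/k$ is a probability measure. So Chebyshev's integral inequality gives $\av{\ell\psi}\ge\psi_0\av\ell$. By \eqref{mix} and Lemma~\ref{mellin},
\[
\frac{\En(RE)}{\En(B)}\ge n+\frac{n-1}2\,(q-\kappa+\kappa\psi_0).
\]
Now $\En(RE)=nR^q\En(E)$. For any $z\in[0,1]$ with $z\le\psi_0$ we have $q-\kappa+\kappa\psi_0\ge qz+(1-z)(q-\kappa)$. Using Lemma~\ref{mellin} once more, we get
\begin{equation}\label{lower}
R^q\,\frac{\En(E)}{\En(B)}-1\ge\frac{q\xi}2\Big(z+(1-z)\,\frac{q+q^2}8\Big).
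\end{equation}
It remains to show that the right-hand side exceeds $\Delta:=R^q\varphi(R)-1$.

\step{II}{The case $R\ge\sqrt2$.}
Here $\xi\ge1/2$ and we can take $z=0.068$. So the right-hand side of \eqref{lower} is at least $q(0.017+0.029\,q)$. On $[\sqrt H,\sqrt{H+1}]$, with $H\ge2$, the usual error bound for linear interpolation gives
\[
\Delta\le\frac{q(q+1)}8\Big(1+\frac1H\Big)^{q/2}\Big(\sqrt{1+1/H}-1\Big)^2<0.01\,q(1+q),
\]
which is smaller.

\step{III}{The case $1<R<\sqrt2$.}
Let $\lambda=\delta/(\sqrt2-1)\in(0,1)$, $a=\log R$ and $a'=\log\sqrt2-a$. We have $e^x-1\le x+0.65x^2$ on $[0,\log2]$, and $e^{-x}-1\le-x+x^2/2$ for $x\ge0$. Hence
\[
\Delta=(1-\lambda)(e^{qa}-1)+\lambda(e^{-qa'}-1)\le q\Delta_1+\frac{q^2}2\,\Delta_2,
\]
where $\Delta_1=a-\lambda\log\sqrt2$ and $\Delta_2=1.3(1-\lambda)a^2+\lambda a'^2$. The quotient
\[
Q:=\frac{2\delta}\xi=1+\frac32\,\delta+\frac{\delta^2}{2(2+\delta)}
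\]
satisfies $(1+\frac23\delta)(1+0.71\delta)\le Q\le1+\frac32\delta+\frac14\delta^2$ for $0\le\delta\le\sqrt2-1$.

We use $\log(1+\delta)\le\delta-\delta^2/(2+\frac43\delta)$ and $\log\sqrt2/(\sqrt2-1)>0.8367$. They give
\[
\frac{2\Delta_1}\xi\le0.1633\,Q-\frac\delta2\,(1+0.71\,\delta)\le\Psi(\delta)-0.0067.
\]
Next, $a\le\delta$ and, by concavity, $a'\le(1-\lambda)\log\sqrt2$. So $\Delta_2\le\lambda(1-\lambda)(0.1202+0.103\lambda)$. Since $Q\le1+0.622\lambda+0.043\lambda^2$, we deduce
\[
\frac{\Delta_2}\xi\le\frac{0.1202+0.0576\lambda-0.108\lambda^2}{2(\sqrt2-1)}\le0.155.
\]
Altogether,
\[
\Delta\le\frac{q\xi}2\big(\Psi(\delta)-0.0067+0.155\,q\big).
\]
By Lemma~\ref{gain} we can take $z=\Psi(\delta)\in(0,0.17]$ in \eqref{lower}. So it is enough to check that
\[
0.155\,q-0.0067<0.10375\,(q+q^2).
\]
This holds for every $q$, because $0.05125^2<4\cdot0.10375\cdot0.0067$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
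Let $\mathfrak e(a)=2\pi\sqrt a+\eps\En(B)a^{1+q/2}$ be the energy of a disc of area $\pi a$. The right-hand side of \eqref{inf} is $\mathcal I:=\min_HH\mathfrak e(1/H)$. Moving $H$ equal discs apart shows that $\inf_\A\F_\eps\le\mathcal I$.

\step{I}{Families of discs.}
We claim that (compare \cite[Lemma~6]{FN}), for positive $a\ne a'$,
\begin{equation}\label{pair}
\mathfrak e(a)+\mathfrak e(a')>\min\Big\{\mathfrak e(a+a'),\,2\,\mathfrak e\Big(\frac{a+a'}2\Big)\Big\}.
\end{equation}
By scaling, which only changes $\eps$, we may assume $a+a'=1$. Write $a'/a=e^{4x}$ with $x>0$. The quantity $X=\sqrt a+\sqrt{a'}\in(1,\sqrt2)$ decreases with $x$, and $Y=a^{1+q/2}+a'^{\,1+q/2}$ satisfies
\[
-\frac{dY}{dX}=(2+q)\,(2\cosh2x)^{-\frac{1+q}2}\,\frac{\sinh qx}{\sinh x}.
\]
Since $q\coth qx\le2\coth2x=\coth x+\tanh x$, the logarithmic derivative in $x$ of the right-hand side is at most $\tanh x-(1+q)\tanh2x<0$. So $Y$ is a strictly concave function of $X$, and \eqref{pair} follows.

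Now minimise $\sum_i\mathfrak e(a_i)$ over a fixed finite number of $a_i\ge0$ with sum $1$. By \eqref{pair}, the nonzero $a_i$ of a minimiser are all equal. Hence $\sum_i\mathfrak e(a_i)\ge\mathcal I$, with equality only for $H$ equal discs with $H$ optimal. The inequality extends to countable families, because $\mathfrak e(a)\to0$ as $a\to0$.

\step{II}{Indecomposable sets.}
Let $E\in\A$ be indecomposable and not a disc, with perimeter $2\pi R$. The point $(R,\varphi(R))$ is a convex combination of two of the points $(\sqrt H,H^{-q/2})$. So Theorem~\ref{ineq} gives
\[
\F_\eps(E)>2\pi R+\eps\En(B)\varphi(R)\ge\mathcal I.
\]
By scaling, an indecomposable set of any area which is not a disc has strictly more energy than some finite family of discs with the same total area.

\step{III}{Conclusion.}
The energy of a set is at least the sum of the energies of its components. The inequality is strict if there are two or more components, because $g>0$. By Steps~I and~II, every finite family of sets of total area $\pi$ therefore satisfies $\sum_i\F_\eps(E^i)\ge\mathcal I$. Equality holds exactly for $H$ equal discs with $H$ optimal. This proves \eqref{inf} and the description of generalised minimisers.

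In particular, $\F_\eps$ has a minimiser in $\A$ if and only if $H=1$ is optimal, and in that case the minimisers are the unit discs. Since $R\mapsto2\pi R+\eps\En(B)R^{-q}$ is convex, $H=1$ is optimal if and only if it is not worse than $H=2$. This is the condition $\eps\le\bar\eps$.
\end{proof}

\end{document}
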